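# Uniqueness of the non-radial Caffarelli–Kohn–Nirenberg extremals and the symmetry-breaking transition in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In all sufficiently large dimensions, and for all subcritical exponents and all weights, we prove that the extremal of the Caffarelli–Kohn–Nirenberg inequality is unique up to symmetries. Throughout the symmetry-breaking region it is non-degenerate and lies on the branch that bifurcates from the Felli–Schneider point. For the interpolation inequalities with θ<1, we prove that the Felli–Schneider threshold is exact outside a window of θ of width O(1/d). Inside the window symmetry breaks earlier and discontinuously. We compute the window and the earlier threshold to leading order.

## 1. Introduction

Let $d\ge3$, $2<p<2d/(d-2)$, $\mathcal C=\mathbb R\times\mathbb S^{d-1}\ni(s,\omega)$, and
$$m=d-1,\qquad \gamma=p-2,\qquad n=\frac{2p}{p-2}>d,\qquad \vartheta=\frac dn .$$
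For $a<\frac{d-2}2$, $b=a+1-\vartheta$ and $\vartheta\le\theta\le1$, the Caffarelli–Kohn–Nirenberg inequality [CKN] is
$$\||x|^{-b}w\|_{L^p}\le C\,\||x|^{-a}\nabla w\|_{L^2}^{\theta}\,\||x|^{-a-1}w\|_{L^2}^{1-\theta}.$$
With $\Lambda=(a-\frac{d-2}2)^2$, the Emden–Fowler transformation turns it into
$$\|u\|_{L^p}^2\le K\big(\|\nabla u\|_{L^2}^2+\Lambda\|u\|_{L^2}^2\big)^\theta\|u\|_{L^2}^{2(1-\theta)},\qquad u\in H^1(\mathcal C),\tag{1}$$
where $K$ is the optimal constant. *Radial* means independent of $\omega$.

Let $J(\mu)=\inf\int(|\nabla u|^2+\mu u^2)/\|u\|_{L^p}^2$. Its minimizers are the extremals of (1) for $\theta=1$, $\Lambda=\mu$. They are the multiples of the *ground states*, that is, the solutions of
$$-\Delta u+\mu u=u^{p-1},\qquad 0<u\in H^1(\mathcal C),\tag{2}$$
with $\int u^p=J(\mu)^{n/2}$. Write $L=-\Delta+\mu-(p-1)u^{p-2}$ and
$$\mu_0=\frac{4m}{p^2-4}=\frac{m(n-2)^2}{4(n-1)},\qquad \Lambda_{\rm FS}=\frac{n\theta-1}{n-1}\,\mu_0 .$$
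Let $\Lambda_s$ be the supremum of the $\Lambda$ for which (1) has a radial extremal.

### Known results

* Ground states exist, are even in $s$ after a translation, and concentrate as $\mu\to\infty$ (Catrina–Wang [CW]). They are axially symmetric (Lin–Wang [LW]).
* The radial solution $u_*$ has Morse index greater than one if $\mu>\mu_0$. At $\mu=\mu_0$, $\ker L$ is spanned by $\partial_su_*$ and the functions $u_*^{p/2}\omega_i$ (Felli–Schneider [FS]).
* For $\mu\le\mu_0$, every solution of (2) is a translate of $u_*$ (Dolbeault–Esteban–Loss [DEL]). Thus $\Lambda_s=\Lambda_{\rm FS}$ if $\theta=1$. Frank–Peteranderl [FP] proved quartic stability at $\mu_0$. Fan–Li–Zhang [FLZ] extended the symmetry of extremals to $L^q$ gradients, again for $\theta=1$.
* For $\theta<1$ one has $\Lambda_s\le\Lambda_{\rm FS}$ [DDFT], strictly if $p$ is near $2$ and $\theta$ near $\vartheta$ [DETT]. Partial symmetry ranges are given in [DETT, DEFT].

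Dolbeault and Esteban [DE] expanded the bifurcating branch near $\mu_0$ and computed it numerically. They conjectured that it contains the extremals. They also predicted that the transition is continuous and occurs at $\Lambda_{\rm FS}$ above a critical $\theta$, and is discontinuous and occurs earlier below it. To my knowledge, the first conjecture was open outside the perturbative regimes $\mu\to\mu_0$ and $\mu\to\infty$, and $\Lambda_s$ had not been determined for any $\theta<1$.

### New results

**Theorem 1.** *There is $d_0$ such that, for all $d\ge d_0$, all $p\in(2,\frac{2d}{d-2})$ and all $\mu>\mu_0$:*

1. *The ground state $u_\mu$ is unique up to translations and rotations.*
2. *$\ker L$ is spanned by $\partial_su_\mu$ and the infinitesimal rotations of $u_\mu$.*
3. *With centre and oriented axis fixed, $\mu\mapsto u_\mu$ is a $C^1$ curve in $H^1$ on $(\mu_0,\infty)$, and it tends to $u_*$ as $\mu\downarrow\mu_0$.*

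So the bifurcating branch is global, has no turning point, and consists exactly of the non-radial ground states.

For $\theta<1$ put $\sigma=(n-1)\frac{\theta-\vartheta}{1-\theta}$. For $r\ge0$ define $\beta(r)\in[1,2]$ and $D(r)\in[0,1]$ by
$$\beta^2-\beta=\frac{2(1-\vartheta)r}{1+r},\qquad D(r)=2\Big(1-\frac1\beta\Big)=\frac{4(1-\vartheta)r}{(1+r)\beta^2},\tag{3}$$
and set
$$\delta_*=\sup_{\rho>0}\frac{1+\rho}{\rho}\int_0^\rho\frac{D(r)-\sigma r}{(1+r)^2}\,dr .$$

**Theorem 2.** *For every $\varepsilon>0$ there is $d_\varepsilon$ such that the following holds for all $d\ge d_\varepsilon$, all $p$ and all $\theta\in[\vartheta,1)$.*

(a) *If $\sigma\ge4(1-\vartheta)+\varepsilon$, then $\Lambda_s=\Lambda_{\rm FS}$, and all extremals are radial for $\Lambda\le\Lambda_{\rm FS}$.*

(b) *If $\sigma\le4(1-\vartheta)-\varepsilon$, then $\Lambda_s<\Lambda_{\rm FS}$ and*
$$\Big|\frac{4(\Lambda_{\rm FS}-\Lambda_s)}{(1-\theta)\,d}-\delta_*\Big|\le\varepsilon .$$
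*If also $\theta>\vartheta$, radial and non-radial extremals coexist at $\Lambda=\Lambda_s$.*

(c) *If $\sigma\ge\varepsilon d$, then for every $\Lambda>0$ the extremal is unique up to multiples, translations and rotations.*

The borderline $\sigma=4(1-\vartheta)$ corresponds to $\theta-\vartheta\sim4\vartheta(1-\vartheta)^2/d$.

**Theorem 3.** *For every $d\ge3$ and every $p$, the conclusion of Theorem 2(a) holds for all $\theta$ sufficiently close to $1$.*

The constants $d_0$ and $d_\varepsilon$ are not computed. Uniqueness in low dimensions, and the exact critical $\theta$ for fixed $d$, remain open.

**Method.** The spectral gap of $L$ vanishes as $\mu\to\mu_0$ and as $p\to2d/(d-2)$, so a limiting argument alone cannot be uniform. We use an identity of Kazdan–Warner type in which the two small factors $\mu-\mu_0$ and $n-d$ appear exactly. We then show that $u^2$, weighted by the volume element, becomes a two-dimensional Gaussian as $d\to\infty$. This leaves one candidate zero mode, which the linearized identity excludes. Uniqueness follows by continuation, a strategy used in [Li, FL].

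## 2. Identities valid in every dimension

From now on $x=\omega_1=\cos\zeta$ and $S=\sin\zeta$. A function is *axial* if it depends only on $(|s|,x)$. A solution of (2) is *admissible* if $\mu>\mu_0$, it is axial, it has Morse index one in $H^1(\mathcal C)$, and
$$\int u^p\le2J(\mu)^{n/2}.$$
Suitably placed ground states with $\mu>\mu_0$ are admissible. Admissible solutions are non-radial by [FS].

By comparison and elliptic estimates, $u\asymp e^{-\sqrt\mu|s|}$ and all derivatives of $u$ are $O(u)$. An $H^1$ solution of $Lw=cu$ and its derivatives are $O((1+|s|)u)$. These bounds justify the integrations by parts at infinity.

Let $u$ be admissible. Since its index is one, $L\ge0$ on functions that are odd in $s$, or odd across a hyperplane containing the axis. The odd zero modes $u_s$ and $\omega_iu_x$ ($i\ge2$) are therefore simple Dirichlet ground states on half-cylinders. This has two consequences.

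* $u$ decreases in $|s|$ and, after orienting the axis, $u_x>0$ for $|x|<1$.
* An element of $\ker L$ orthogonal to these $d$ modes is even under all these reflections, hence axial.

We use the notation
$$\langle f\rangle=\frac{\int fu^2}{\int u^2},\quad W=\gamma u^\gamma,\quad B=\langle W\rangle,\quad G=\frac{Su_x}u=\frac{|\nabla_\omega u|}{u},\quad Q=\frac{S^2u_{xx}}u,$$
$$t=\langle G^2\rangle,\quad \lambda=\frac{m(\mu-\mu_0)}{n-d},\quad \alpha=\sqrt{\frac m{n-1}},\quad \chi=\cosh\alpha s,\quad h=\chi x .$$

**Lemma 4.** *Every admissible solution satisfies*
$$\langle u_s^2/u^2\rangle=\frac B{n\gamma},\qquad B=\frac{\gamma n}{n-1}(\mu+t)\ge\frac m2,\tag{4}$$
$$\langle hG^2\rangle=\lambda\langle h\rangle,\tag{5}$$
$$\langle h\rangle=\frac2m\langle\chi SG\rangle,\qquad\langle hG^2\rangle=\frac2{m+2}\langle\chi SGQ\rangle.\tag{6}$$

*Proof.* For a vector field $Y$ and a decaying function $v$, integration by parts gives
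$$\int(-\Delta v+\mu v-|v|^\gamma v)\Big(Y\!\cdot\!\nabla v+\frac{\operatorname{div}Y}pv\Big)=\int\Big[\nabla Y(\nabla v,\nabla v)-\frac{\operatorname{div}Y}n(|\nabla v|^2+\mu v^2)-\frac{\Delta\operatorname{div}Y}{2p}v^2\Big].$$
Taking $v=u$, $Y=s\partial_s$ and using $\int u^p=\int(|\nabla u|^2+\mu u^2)$ gives (4).

Next take $Y=\chi\nabla_\omega x-\chi'x\,\partial_s$. This is allowed because $\alpha<(n-2)\alpha=2\sqrt{\mu_0}$. We have
$$\nabla Y(\nabla v,\nabla v)=-h(|\nabla_\omega v|^2+\alpha^2v_s^2),\qquad\operatorname{div}Y=-n\alpha^2h,\qquad\Delta h=-(n-2)\alpha^2h .$$
So the right-hand side equals
$$-(1-\alpha^2)\int h\,\big(|\nabla_\omega v|^2-\lambda v^2\big),\tag{7}$$
which proves (5). Finally, (6) follows from the formulas $\int xf=\frac1m\int S^2f_x$ and $\int xS^2f=\frac1{m+2}\int S^4f_x$ on $\mathbb S^m$. ∎

On axial functions, for $j=1,2$,
$$S^j\partial_x^j(-\Delta)=\big(-\Delta+j(m+j-2)S^{-2}\big)S^j\partial_x^j .$$
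Put $L_2=L+2mS^{-2}$. Differentiating (2) once and twice in $x$ gives the first two formulas below. The third follows from the first.
$$\begin{aligned}L_2(uG)&=(m+1)S^{-2}uG,\qquad L_2(uQ)=(1+\gamma)uWG^2,\\ L_2(uG^2)&=u\big(2S^{-2}G^2+WG^2-2|\nabla G|^2\big).\end{aligned}\tag{8}$$

**Lemma 5.** *Suppose $L_2(uF)=uR$ off the axis and $|F|\le CS(1+|s|)$. Then, for $1<q\le2$,*
$$\langle G^{2-q}F_+^q\rangle\le m^{-q}\langle G^{2-q}R_+^q\rangle .$$
*In particular $Q\ge0$.*

*Proof.* By (8), $f=F/G$ satisfies
$$-\operatorname{div}(u^2G^2\nabla f)+(m+1)S^{-2}u^2G^2f=u^2GR.$$
Test with $\eta^2f_+^{q-1}$, where $\eta$ cuts off the axis and infinity. The cut-off error is at most $C\langle G^{2-q}F_+^q|\nabla\eta|^2\rangle$, which tends to zero. Hence $m\langle G^2f_+^q\rangle\le\langle GR_+f_+^{q-1}\rangle$, and Hölder's inequality concludes. For the last claim take $F=-Q$. ∎

## 3. The Gaussian limit

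Put $r=4\lambda/m^2$.

**Proposition 6.** *As $d\to\infty$, uniformly in $p$ and in the admissible solution,*
$$t-\lambda=\frac m4\big(D(r)+o(1)\big),\qquad\mu+t=\frac{(n-1)m}4\big(1+r+o(1)\big),\tag{9}$$
$$t\le\Big(1+\frac{4(1-\vartheta)+o(1)}m\Big)\lambda .\tag{10}$$

In Sections 3 and 4 we take an arbitrary sequence of admissible solutions with $d\to\infty$, and we pass to subsequences freely. This proves the uniform statements. Constants are independent of $d,p,\mu$. Note that $\gamma m=4\vartheta+o(1)$. The axis has codimension $m$, so fixed negative powers of $S$ cause no boundary terms.

Let $Ef=\int fu^p/\int u^p$, and let $\|\cdot\|_q$ be the norm of $L^q(E)$. We write $f=O_q(A)$ if $\|f\|_q=O(A)$, and $f=O_*(A)$ if this holds for every fixed $q<\infty$. The symbols $o_q$ and $o_*$ are defined likewise. Set
$$\mathcal A=W^{-1}(\Delta+2\nabla\log u\cdot\nabla),\qquad\Gamma(f)=\frac{|\nabla f|^2}W,\qquad\mathcal E(f,g)=-E[f\mathcal Ag]=\frac{\langle\nabla f\cdot\nabla g\rangle}B,$$
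and $\mathcal E(f)=\mathcal E(f,f)$. Then $\langle f\rangle=E[fB/W]$ and $L(uf)=-uW(\mathcal A+1)f$.

### Step 1. Functional inequalities

With $\operatorname{Ent}f^2=E[f^2\log(f^2/Ef^2)]$, we have
$$\|f-Ef\|_2^2\le\mathcal E(f),\qquad\operatorname{Ent}f^2\le p\,\mathcal E(f)+Ef^2 .\tag{11}$$
The first inequality says that the index is one. For the second, apply the definition of $J$ to $uf$ and use admissibility. This gives $\|f\|_p^2\le2^{2/n}(Ef^2+\gamma\mathcal E(f))$. If $Ef^2=1$, Jensen's inequality gives $\operatorname{Ent}f^2\le\frac n2\log\|f\|_p^2$, and (11) follows.

Let $q=2,4,8,\dots$. Apply the Poincaré inequality in (11) to $|f-Ef|^{q/2}$, and use
$$(q-1)E[f^{q-2}\Gamma(f)]=-E[f^{q-1}\mathcal Af].$$
Hölder's inequality and induction on $q$ yield
$$\|f-Ef\|_q\le C_q\min\big\{\|\Gamma(f)^{1/2}\|_q,\ \|\mathcal Af\|_q\big\}.\tag{12}$$
We also have
$$-f\mathcal Af\le f^2+|fH|\quad\Longrightarrow\quad\|f\|_q\le C_q(\|f\|_1+\|H\|_q).\tag{13}$$
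Indeed, if $\|f\|_q\ge\|H\|_q$, then $g=|f|^{q/2}$ satisfies $\mathcal E(g)\le C_q\|g\|_2^2$. Since $\operatorname{Ent}g^2\ge2\|g\|_2^2\log(\|g\|_2/\|g\|_1)$, (11) gives $\|f\|_q\le C_q\|f\|_{q/2}$. Now iterate.

### Step 2. $W$ and $\chi$ are almost constant

Let $\xi=\log W-E\log W$. By (2), $\mathcal A\xi\ge\Gamma(\xi)/\gamma-1$. For $|j|\le\gamma^{-1/2}$, testing with $e^{j\xi}$ gives $E[e^{j\xi}\Gamma(\xi)]\le2\gamma Ee^{j\xi}$. So by (11),
$$Ee^{j\xi}\le(1-j^2\gamma/2)^{-1}(Ee^{j\xi/2})^2 .$$
Iterating, as in [AS], we get $Ee^{|\xi|/\sqrt\gamma}\le C$. Since $E[B/W]=1$,
$$B/W=1-\xi+O_*(\gamma),\qquad(B/W)^{\pm1}=1+O_*(m^{-1/2}).\tag{14}$$
In particular $O_*$ and $o_*$ mean the same for $E$ and for $\langle\cdot\rangle$.

Let $\zeta_0=E\zeta$, $x_0=\cos\zeta_0$, $S_0=\sin\zeta_0$, and
$$z=\sqrt B\,s,\qquad y=\sqrt B\,(\zeta-\zeta_0).$$
By (12), $y$ and $z$ are $O_*(1)$.

Expanding $\int|\nabla(uf)|^2\ge0$ gives $\mu\langle f^2\rangle\le\langle|\nabla f|^2\rangle+\frac B\gamma Ef^2$. With (11), this yields, for fixed $j$,
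$$E\sinh^2js\le\frac{j^2}B\langle\cosh^2js\rangle\le\frac{j^2}{\gamma(\mu-j^2)}E\cosh^2js .$$
The last factor in front of the expectation tends to zero. Thus $\chi=O_*(1)$. Since $0\le\chi-1\le s^2\chi$, we get $\chi=1+O_*(1/B)$.

### Step 3. $S$ and $G$ are almost constant

By (8),
$$\mathcal AG=MG,\qquad M=\frac{m-1}{WS^2}-1\ge-1 .$$
So (13) gives $G=O_*(EG)$. By (14) and Hölder's inequality, $EG$, $\langle G\rangle$ and $\sqrt t$ are comparable.

The identity $E[MG]=0$ reads $(m-1)\langle G/S^2\rangle=B\,EG$. Also $\langle SG\rangle=\frac m2\langle x\rangle\le\frac m2$. Hence $\langle G\rangle^3\le\langle SG\rangle^2\langle G/S^2\rangle$ implies
$$t\le CmB .\tag{15}$$

Integrating the divergence of $u^2xS^{1-q}\partial_\zeta$ gives $(m-q)\langle S^{-q}\rangle\le\langle S^{1-q}(m+2G)\rangle$. Therefore $1/S=O_*(\sqrt{B/m})$. Applying (11) to $\omega_2,\dots,\omega_d$ gives $ES^2\le m/B$. Since $|S-S_0|\le|y|/\sqrt B$, we obtain $BS_0^2\asymp m$. Taylor's formula then gives
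$$(S/S_0)^{\pm1}=1\pm\frac{x_0}{S_0\sqrt B}\,y+O_*(1/m).\tag{16}$$
Thus $M=\frac{m-1}{BS_0^2}-1+O_*(m^{-1/2})$, and $E[MG]=0$ forces $M=O_*(m^{-1/2})$. Applying (12) to $G$, we conclude that
$$BS_0^2=m\big(1+O(m^{-1/2})\big),\qquad G=\sqrt t\,\big(1+O_*(m^{-1/2})\big).\tag{17}$$
By (15), $g:=2(G-EG)/\sqrt B$ is $O_*(1)$.

### Step 4. The drift is almost linear

Put
$$Z_1=-\frac{2u_s}{u\sqrt B},\qquad Z_2=\frac{2G-(m-1)\cot\zeta}{\sqrt B}.$$
For functions of $(z,y)$,
$$\mathcal Af=\frac BW(f_{zz}+f_{yy}-Z_1f_z-Z_2f_y),\qquad\langle f_z\rangle=\langle Z_1f\rangle,\qquad\langle f_y\rangle=\langle Z_2f\rangle .$$
Since $\cot\zeta_0-\cot\zeta=\sin(\zeta-\zeta_0)/(SS_0)$,
$$Z_2=\frac{2EG-(m-1)\cot\zeta_0}{\sqrt B}+g+y+O_*(m^{-1/2}).$$
As $\langle Z_2\rangle=0$, the constant term is $O(m^{-1/2})$. Hence
$$Z_2=g+y+o_*(1),\qquad2\sqrt{t/(mB)}=x_0+o(1).\tag{18}$$

By (4), $\langle Z_1^2\rangle=1-2/n$. So $\mathcal E(\log u+(EG)\zeta)=\frac14\langle Z_1^2+g^2\rangle\le C$, and (11) and (14) give
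$$B/W=1+\gamma\sqrt{t/B}\;y+O_2(\gamma).\tag{19}$$
Combining (16), (17) and (19),
$$M=\text{const}-\big(2x_0/\sqrt m-\gamma\sqrt{t/B}\big)y+O_2(1/m).$$
Now $\mathcal Ag=2MG/\sqrt B=2M\sqrt{t/B}+o_*(1)$ has mean zero. Using (18), we find
$$\mathcal Ag=-ky+o_2(1),\qquad k:=\lim2(1-\vartheta)x_0^2 .$$

Let $\nu=\lim Ey^2$. Since $\mathcal E(y)=1$, we have $\nu\le1$. From $\langle yZ_2\rangle=1$ and (18),
$$\langle yg\rangle\to1-\nu,\qquad\langle Z_2g\rangle=\mathcal E(g,y)\to k\nu,\qquad\langle Z_2^2\rangle\to1+k\nu,\qquad\mathcal E(g)\to k(1-\nu).$$
The inequality $\mathcal E(g,y)^2\le\mathcal E(g)$ gives $\nu+k\nu^2\le1$ if $k>0$, and this also holds if $k=0$. The Cauchy–Schwarz inequality for $\langle yZ_2\rangle=1$ gives the reverse bound.

So equality holds. Thus $\beta:=1/\nu\ge1$ solves $\beta^2-\beta=k$, and $\langle(Z_2-\beta y)^2\rangle\to0$. In the same way, $\langle Z_1^2\rangle\to1$, $\langle zZ_1\rangle=1$ and $Ez^2\le1$ give $\langle(Z_1-z)^2\rangle\to0$. Since $\mathcal AZ_1=-Z_1$, (13) gives $Z_1=O_*(1)$. By interpolation,
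$$Z_1=z+o_*(1),\qquad Z_2=\beta y+o_*(1),\qquad g=(\beta-1)y+o_*(1).\tag{20}$$

### Step 5. Proof of (9)

By (6), $\langle h\rangle\sim\frac2mS_0\sqrt t$. Also $h=x_0-S_0y/\sqrt B+O_*(1/B)$. With (17) and (20), this gives
$$\frac h{\langle h\rangle}-1=-\frac m{2\sqrt{tB}}\big(y+o_*(1)\big),\qquad G^2-t=\sqrt{tB}\,\big((\beta-1)y+o_*(1)\big).\tag{21}$$
By (5), the $\langle\cdot\rangle$-mean of the product of these two expressions is $\lambda-t$. Hence
$$t-\lambda=\frac m2\Big(1-\frac1\beta+o(1)\Big).$$
Since $\mu+\lambda=\mu_0+(n-1)mr/4$, the second formula in (9) follows. Then (4) gives $B\sim m(1+r)$, and (17) gives $x_0^2=\frac r{1+r}+o(1)$. So $\beta=\beta(r)+o(1)$, which proves (9).

### Step 6. The regime $r\to0$, and proof of (10)

If $r$ stays away from $0$, then (10) follows from (9) and $D(r)\le4(1-\vartheta)r$.

Suppose $r\to0$. Then $B\sim m$, $S_0\to1$ and $\chi S=S_0+o_*(m^{-1/2})$. Lemma 5 with $q=2$ and $F=\pm(Q-\sqrt t\,G)$ gives $\langle F^2\rangle=o(t^2)$. By (8), $-\mathcal AQ\le Q+(1+\gamma)G^2$, so (13) gives $Q=O_*(t)$. By interpolation, (5) and (6),
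$$Q=t(1+o_*(1)),\qquad\lambda\sim t.\tag{22}$$

Next, for $F,R$ as in Lemma 5 and any constant $A$,
$$\langle\chi SGF\rangle\le\frac{\sqrt t}m\Big(A+o(|A|)+C\|(R-A)_+\|_{7/4}\Big).\tag{23}$$
To see this, apply Lemma 5 with $q=3/2$ to $\tilde F=F-AG/(m\sqrt t)$, whose right-hand side is $R-A(1+o_*(1))$. Then use
$$\langle\chi G\tilde F_+\rangle\le\langle\chi^3G^2\rangle^{1/3}\langle G^{1/2}\tilde F_+^{3/2}\rangle^{2/3}.$$

For $F=G^2-Q$, (8) gives $R\le(2S^{-2}-\gamma W)G^2=t(2-4\vartheta+o_*(1))$. So (23) yields
$$\langle\chi SG(G^2-Q)\rangle\le(2-4\vartheta+o(1))\,t^{3/2}/m .$$
Moreover $\langle G(G^2-t)\rangle\ge0$ and $G^2-t=O_*(t/\sqrt m)$. Hence $\langle\chi SG(G^2-t)\rangle\ge-o(t^{3/2}/m)$. Therefore
$$\lambda=\frac m{m+2}\,\frac{\langle\chi SGQ\rangle}{\langle\chi SG\rangle}\ge t\Big(1-\frac{4(1-\vartheta)+o(1)}m\Big).$$
This completes the proof of Proposition 6. ∎

## 4. The linearized equation

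Let $u$ be admissible. Let $w\in H^1$ be axial and satisfy $Lw=-\dot\mu u$ for some $\dot\mu\in\mathbb R$. Write $\dot\lambda=m\dot\mu/(n-d)$, and let $\dot t$ be the derivative of $t$ in the direction $w$.

**Proposition 7.** *If $d$ is large and $(w,\dot\mu)\ne(0,0)$, then $\dot\lambda\ne0$. Moreover $\dot t/\dot\lambda\to1$ uniformly as $d\to\infty$. In particular $L$ has no axial kernel.*

*Proof.* The function $\phi=w/u-\dot\mu/B$ satisfies
$$(\mathcal A+1)\phi=H:=\frac{\dot\mu}B\Big(\frac BW-1\Big).\tag{24}$$
So $E\phi=0$. Also $\phi\not\equiv0$, since otherwise $\dot\mu=0$ and $w=0$. Normalize $\mathcal E(\phi)=1$, and put
$$\dot G=S\phi_x=-\sqrt B\,\phi_y,\qquad T=G\dot G+(G^2-t)\phi,\qquad P=S^2(u\phi)_{xx}/u .$$
Then $\|\phi\|_2\le1$, $\dot G=O_q(\sqrt B)$ for $q<2$, and $\dot t=2\langle T\rangle$.

Differentiate the identity leading to (7) along $(u+\epsilon w,\mu+\epsilon\dot\mu)$. By (5), we may replace $w$ by $u\phi$. The result is
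$$\dot\lambda=2\Big\langle\frac h{\langle h\rangle}\big(T+(t-\lambda)\phi\big)\Big\rangle.\tag{25}$$
Integrating by parts as in (6) gives the equivalent form
$$\dot\lambda\langle\chi SG\rangle=\frac m{m+2}\big\langle\chi S[(\dot G+G\phi)Q+GP]\big\rangle-\lambda\big\langle\chi S(\dot G+2G\phi)\big\rangle.\tag{26}$$
Along a subsequence, either $t\ge cm$ for some $c>0$ (Case I), or $t=o(m)$ (Case II). In Case II, (18) gives $x_0\to0$, so $r\to0$ and Step 6 applies.

**Step 1: $|\dot\lambda|\le C\sqrt{tB}$.** In Case I we have $m\le C\sqrt{tB}$, and the bound follows from (9), (21) and (25).

In Case II, apply $S^2\partial_x^2$ to $L(u\phi)=-\dot\mu u(1-W/B)$. This gives $L_2(uP)=uR$ with
$$R=(1+\gamma)W\big[2G\dot G+(Q+(1+\gamma)G^2)\phi\big]-\dot\mu\Big[Q-(1+\gamma)\frac WB(Q+\gamma G^2)\Big].$$
By (19) and (22), the last bracket is $O_{7/4}(\gamma t)$. Since $\gamma|\dot\mu|\le4|\dot\lambda|/m$ and $t=o(m)$,
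$$R=2m\sqrt t\,\dot G+o_{7/4}\big(m\sqrt{tB}+|\dot\lambda|\big).\tag{27}$$
Now (23), with $A=0$ and $F=\pm P$, gives
$$|\langle\chi SGP\rangle|\le Ct\sqrt B+o(\sqrt t\,|\dot\lambda|).$$
Inserting this in (26) proves the bound.

**Step 2: $\phi$ is asymptotically $\pm y$.** By Step 1, (15) and (19), $H=c_1y+o_2(1)$ for a constant $c_1$.

Let $V^2$ be the density of $(z,y)$ under $\langle\cdot\rangle$, extended by zero to $\mathbb R^2$. Then $\nabla V=-\frac12(Z_1,Z_2)V$. So $V$ is bounded in $H^1(\mathbb R^2)$, and $V^2$ has bounded moments. By Rellich's theorem and (20), $V^2$ converges in $L^1$ to the Gaussian probability density $V_\infty^2\propto e^{-(z^2+\beta y^2)/2}$. By (14), so does the density of $E$.

The functions $V\arctan\phi$ are also bounded in $H^1(\mathbb R^2)$. Hence $\phi\to\phi_\infty$ almost everywhere along a subsequence. By (11), $E[\phi^2\log_+\phi^2]\le C$. This uniform integrability gives
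$$E(\phi-\Pi)^2\to\int(\phi_\infty-\Pi)^2V_\infty^2\qquad\text{for every polynomial }\Pi(z,y).$$

Let $\Pi$ be the product of the Hermite polynomials of degree $i$ in $z$ and degree $j$ in $\sqrt\beta\,y$. By (20), $\mathcal A\Pi=-(i+\beta j)\Pi+o_2(1)$. Testing (24) with $\Pi$ gives
$$(1-i-\beta j)\int\phi_\infty\Pi\,V_\infty^2=c_1\int y\,\Pi\,V_\infty^2 .$$
Since $\beta\ge1$ and $\phi_\infty$ is even in $z$, it follows that $\phi_\infty=c_2y$.

Thus $\|\phi-c_2y\|_2\to0$. As $\mathcal A(\phi-c_2y)=O_2(1)$, also $\mathcal E(\phi-c_2y)\to0$, and so $c_2^2=1$. Change the sign of $(w,\dot\mu)$ so that $c_2=-1$. Then, for $q<2$,
$$\phi=-y+o_2(1),\qquad\dot G=\sqrt B(1+o_q(1)),\qquad T=\sqrt{tB}\big(1-(\beta-1)y^2+o_q(1)\big).$$
In particular $\dot t\sim2\sqrt{tB}/\beta$.

**Step 3: $\dot\lambda\sim\dot t$.** In Case I let $\kappa=m/\sqrt{tB}$, which is bounded. The odd moments of $y$ tend to zero, so (9), (21) and (25) give
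$$\dot\lambda-\dot t=m\Big(\frac{\kappa(\beta-1)}{2\beta^2}+o(1)\Big).$$
If $\kappa$ stays away from zero, then $t\le Cm$, so $x_0\to0$ and $\beta=1$. In either event $\dot\lambda-\dot t=o(m)=o(\sqrt{tB})$.

In Case II, $\beta=1$. Apply (23) and (27) with $F=\pm P$ and $A=\pm2m\sqrt{tB}$. This gives $\langle\chi SGP\rangle\sim2t\sqrt B$. Since $G\phi=o_q(\sqrt B)$ for $q<2$, (22) and (26) give
$$\dot\lambda\sqrt t=(1+2-1+o(1))\,t\sqrt B .$$
Thus $\dot\lambda\sim2\sqrt{tB}\sim\dot t$. ∎

## 5. Proof of Theorem 1

Let $d$ be large. By Proposition 7 and Section 2, the kernel at any admissible solution is spanned by the $d$ symmetry modes. This proves assertion 2.

**Continuation.** Start from an axial ground state at $\mu_1>\mu_0$. Apply the implicit function theorem to $u-(-\Delta+\mu)^{-1}u_+^{p-1}$ on axial functions. It continues any admissible solution to a unique local $C^1$ curve of positive solutions. The $d$ symmetry modes persist, so by continuity of eigenvalues the index remains one.

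We check that the energy bound persists as $\mu$ decreases. Along the curve, $\frac d{d\mu}\int u^p=\frac n2\int u^2$. By (4),
$$\frac d{d\mu}\log\int u^p=\frac{n-1}{2(\mu+t)}.$$
The function $J$ is concave. At its points of differentiability, $\log J^{n/2}$ obeys the same formula, with $t$ replaced by the value $\tilde t$ of a ground state. By (9), $t-\tilde t=o(m)$ uniformly. Since $d\mu=\frac14(n-d)m\,dr$, as long as the curve is admissible we have
$$\log\frac{\int u^p}{J^{n/2}}\le o(1)\int_0^\infty\frac{dr}{(1+r)^2}<\log\frac32 .$$

Bounded sets of $H^1$ functions that are positive, even and decreasing in $|s|$ are precompact in $L^p$. By (2), the curve is therefore precompact in $H^1$. Its limit points are non-zero, because $\int u^p\ge J^{n/2}$, and those with $\mu>\mu_0$ are admissible. Hence the curve extends to $(\mu_0,\mu_1]$. By [DEL], it tends to $u_*$ as $\mu\downarrow\mu_0$.

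**Any two such curves agree.** The rescaling $v(s,\omega)=\mu^{-1/\gamma}u(s/\sqrt\mu,\omega)$ turns (2) into
$$-v_{ss}-\mu^{-1}\Delta_\omega v+v=v_+^{p-1},$$
whose radial solution $v_*$ does not depend on $\mu$. At $\mu_0$ the axial kernel is spanned by $\varphi=v_*^{p/2}x$, and $\int\varphi\,\Delta_\omega\varphi\ne0$. By the Crandall–Rabinowitz theorem [CR], the non-radial axial solutions $(\mu,v)$ near $(\mu_0,v_*)$ form a single curve, parametrized by $e=\int v\varphi$.

On each of our curves, $e$ is continuous, positive (because $u_x>0$), and tends to zero as $\mu\downarrow\mu_0$. So any two of them meet. By local uniqueness they coincide on their common interval. Since $\mu_1$ and the initial ground state were arbitrary, assertions 1 and 3 follow. ∎

## 6. Proofs of Theorems 2 and 3

Let $\theta<1$ and $\tau=\int|\nabla u|^2/\int u^2$. For $\mu>\Lambda$,
$$\tau+\mu\ge\Big(\frac{\tau+\Lambda}\theta\Big)^\theta\Big(\frac{\mu-\Lambda}{1-\theta}\Big)^{1-\theta},$$
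with equality exactly when $\Lambda=\Lambda^\theta:=\theta\mu-(1-\theta)\tau$. This is the parametrization of [DE]. It follows that
$$K^{-1}=\theta^\theta(1-\theta)^{1-\theta}\inf_{\mu>\Lambda}e^{\Phi_\Lambda(\mu)},\qquad\Phi_\Lambda=\log J-(1-\theta)\log(\mu-\Lambda).$$
The extremals of (1) are exactly the multiples of the ground states at minimum points of $\Phi_\Lambda$, and they satisfy $\Lambda^\theta=\Lambda$. They are radial if and only if $\mu\le\mu_0$. If $\theta>\vartheta$, minimum points exist, because $J(\mu)\asymp\mu^{1-\vartheta}$ at infinity [CW].

For $\Lambda'<\Lambda$, the difference $\Phi_{\Lambda'}-\Phi_\Lambda$ increases strictly in $\mu$. So the values of $\Lambda$ with a radial extremal form an initial interval.

By (4), which also holds for radial solutions with $t=0$, ground states satisfy
$$\Lambda^\theta-\Lambda_{\rm FS}=\frac{n(1-\theta)}{n-1}\Big[\Big(1+\frac\sigma m\Big)\lambda-t\Big].\tag{28}$$
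Moreover $J'/J=1/(\mu+\tau)$ almost everywhere, so
$$\Phi_\Lambda'=\frac{\Lambda^\theta-\Lambda}{(\mu+\tau)(\mu-\Lambda)}.\tag{29}$$

**Proof of Theorem 2(a).** By (10) and (28), $\Lambda^\theta>\Lambda_{\rm FS}$ for every non-radial ground state. Radial ones have $\Lambda^\theta\le\Lambda_{\rm FS}$. ∎

**Proof of Theorem 2(c).** By Theorem 1, Proposition 7 and (28), $\Lambda^\theta$ is a strictly increasing function of $\mu$. So the minimum point is unique, and so is its ground state. ∎

**Proof of Theorem 2(b).** Here $0\le\sigma\le4$. Since $D(r)=4(1-\vartheta)r+O(r^2)$ and $D\le1$, we have $0<c(\varepsilon)\le\delta_*\le1$. Write
$$\Lambda=\Lambda_{\rm FS}-c_\theta\delta,\qquad c_\theta=\frac{nm(1-\theta)}{4(n-1)},\qquad0<\delta\le2,$$
and use $r$ as the variable. By (9) and (28), $\Lambda^\theta-\Lambda=c_\theta\Psi(r)$, where
$$\Psi=\delta+(m+\sigma)r\quad(r\le0),\qquad\Psi=\delta+\sigma r-D(r)+o(1)\quad(r>0).$$
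The minimum of $\Phi_\Lambda$ over $r\le0$ is at $r_*=-\delta/(m+\sigma)$.

We have $\mu-\Lambda=(1-\theta)(\mu+\tau)+c_\theta\Psi$. So (9) and (29) give, uniformly for $r\ge r_*$,
$$\frac{n-1}{1-\vartheta}\,\frac{d\Phi_\Lambda}{dr}=(1+o(1))\frac{\Psi(r)}{(1+r)^2}.$$
The integral of this expression over $[r_*,0]$ is positive and $O(1/m)$. Since $\Psi$ is bounded below on $r\ge0$, the integral over $[0,\rho]$ equals
$$I(\rho)+o\Big(|I(\rho)|+\frac\rho{1+\rho}\Big),\qquad I(\rho)=\int_0^\rho\frac{\delta+\sigma r-D(r)}{(1+r)^2}\,dr .$$

Fix $0<\eta<c(\varepsilon)$, and let $d$ be large.

* If $\delta=\delta_*+\eta$, then $I(\rho)\ge\eta\rho/(1+\rho)$ for all $\rho$. So $r_*$ is the global minimum, and there is a radial extremal.
* If $\delta=\delta_*-\eta$, then $I(\rho)\le-\frac\eta2\rho/(1+\rho)$ for some $\rho$. Since $D\le4r$, necessarily $\rho\ge\eta/8$. So $r_*$ is not a global minimum, and there is no radial extremal.

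This proves $\Lambda_s<\Lambda_{\rm FS}$ and the asymptotic formula.

Now let $\theta>\vartheta$. As $\Lambda\to\Lambda_s$, minimum points stay in a compact subset of $(\Lambda_s,\infty)$. Taking limits from both sides gives minimum points $\mu_-\le\mu_0\le\mu_+$ of $\Phi_{\Lambda_s}$. Neither equals $\mu_0$, because $\Lambda^\theta(\mu_0)=\Lambda_{\rm FS}\ne\Lambda_s$. This proves coexistence. ∎

**Proof of Theorem 3.** Fix $d$ and $p$; constants may now depend on them. Since $\sigma\to\infty$ as $\theta\to1$, by (28) it suffices to bound $t/\lambda$ over all non-radial ground states.

Inequality (1) with $\theta=\vartheta$ gives $(\tau+\mu)^{1-\vartheta}\le CJ(\mu)\le C\mu^{1-\vartheta}$, so $t\le C\mu$. Only the limit $\mu\downarrow\mu_0$ remains. In that limit $u\to u_*$ in $H^1$ and uniformly, by compactness, [DEL] and elliptic estimates.

View $u_x$ as an axial function on $\mathbb R\times\mathbb S^{m+2}$, and $u_{xx}$ as one on $\mathbb R\times\mathbb S^{m+4}$. By (8) and $u_{xx}\ge0$,
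$$(-\Delta+\mu+m)u_x=(1+\gamma)u^\gamma u_x,\qquad(-\Delta+\mu+2m+2)u_{xx}\ge\gamma u^{\gamma-1}u_x^2 .$$
Let $\epsilon=\max u_x$, and fix $j\in(\alpha/2,\sqrt{\mu_0})$. The maximum principle gives $u\le Ce^{-j|s|}$ and $u_x\le C\epsilon e^{-j|s|}$. Hence $t\le C\epsilon^2$ and $\langle\chi SG\rangle\le C\epsilon$.

The maximum of $u_x$ is attained in a fixed compact set, so Harnack's inequality gives $u_x\ge c\epsilon$ for $|s|\le2$. The inequality for $u_{xx}$ then gives $u_{xx}\ge c\epsilon^2$ for $|s|\le1$. Thus $\langle\chi SGQ\rangle\ge c\epsilon^3$. By (5) and (6), $\lambda\ge c\epsilon^2\ge c't$. ∎
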